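\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\mathbf{a}}
\newcommand{\gb}{\mathbf{b}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Exponent of Voronoi Diagrams of Lines and Flats\\ at Polynomial Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $n^\eps$, the worst-case complexity of the Euclidean Voronoi diagram of $n$ lines in $\R^d$, for every fixed $d$, when the lines are given by integer coordinates with $O(\log n)$ bits. We prove the bound $O(n^{\lceil 2d/3\rceil+\eps})$. It improves the $O(n^{d+\eps})$ bound for general lower envelopes and matches a construction of Glisse. For $k$-dimensional flats the exponent is $\lfloor (k+1)(d+1)/(k+2)\rfloor$, which is tight for all $k<d$.

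Both results follow from an upper bound theorem for intersections of convex quadrics of rank $k$. Its proof has two steps. First, we show that a complexity of $n^{r-1+\eps}$ forces, in the limit, a \emph{grid} of $r$ independent continuous families of sites. Then we show that one can always remove $k+2$ dimensions from a grid while losing at most $k+1$ families.

The bounds also hold in expectation for arbitrary real inputs after a random perturbation of inverse-polynomial size. The worst case over unperturbed real inputs remains open.
\end{abstract}

\noindent\textbf{Keywords:} Voronoi diagram, lines, flats, higher dimensions, combinatorial complexity, upper bound theorem.

\section{Introduction}

The Voronoi diagram of a set of sites subdivides space according to the nearest site. Its complexity, the total number of its faces of all dimensions, limits every algorithm that builds it. This paper concerns the Euclidean Voronoi diagram of $n$ lines, and more generally of $n$ flats, in $\R^d$ for fixed $d$.

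For point sites the complexity has long been known. The diagram lifts to a convex polyhedron in $\R^{d+1}$~\cite{ES86}. McMullen's upper bound theorem~\cite{McMullen70} then gives $O(n^{\lceil d/2\rceil})$, and this is tight~\cite{Klee80}.

For lines, the lifted body is curved, and no such theorem has been available. The best general upper bound is Sharir's $O(n^{d+\eps})$ bound for lower envelopes~\cite{Sharir94}, which uses nothing about lines beyond their algebraic degree. In $\R^3$, closing the gap between this bound and $\Omega(n^2)$~\cite{Aronov02} is a well-known problem~\cite{MO01}. Near-quadratic bounds are known there for polyhedral distance functions~\cite{Chew98}, for lines with a fixed number of orientations~\cite{KS03}, and for lines in one ruling of a quadric~\cite{PH26}. The diagrams of three and four lines are described in~\cite{Everett09,PW26}. Papadopoulou, Suderland, and Wang~\cite{PSW26} sweep the farthest diagram through a family of convex bodies and classify the events by the points where a sphere touches the lines. Their paper was our starting point. We also rely on convexity and on contact points, although we do not use their results.

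In higher dimensions the gap grows with $d$. Barequet, Papadopoulou, and Suderland~\cite{BPS24} showed that the farthest diagram of lines can have $\Theta(n^{d-1})$ unbounded features. For the nearest diagram, Glisse~\cite{Glisse21} constructed lines with complexity $\Omega(n^{\lceil 2d/3\rceil})$, and $k$-flats with an exponent of about $\frac{k+1}{k+2}d$. He left open whether the truth is closer to these bounds or to $n^d$.

In this paper we show that Glisse's exponents are the right ones for inputs of polynomial precision, that is, for integer coordinates bounded by an arbitrary fixed power of $n$.

\paragraph{Contribution.}
Consider $n$ flats of dimension at most $k$ in $\R^d$, in general position, spanned by integer points with coordinates in $[-\Delta,\Delta]$. We prove that, for every $\eps>0$, their Voronoi diagram has complexity
\[
O\bigl(n^{\rho+\eps}+\Delta^\eps\bigr),\qquad
\rho=\Bigl\lfloor\frac{(k+1)(d+1)}{k+2}\Bigr\rfloor
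\]
(Theorem~\ref{thm:voronoi}). For points, $\rho$ is the classical exponent $\lceil d/2\rceil$. For lines it is $\lceil 2d/3\rceil$: it equals $2$ in $\R^3$, $4$ in $\R^6$, and $8$ in $\R^{12}$. The exponent is attained with $\Delta=n^{O(1)}$ for all $k<d$ (Proposition~\ref{prop:lower}). Thus, in contrast to bounds on the spread of a point set~\cite{Erickson05}, the precision assumption does not exclude the known worst-case examples. We do not prove the bound for arbitrary real coordinates, except after a small random perturbation (Corollary~\ref{cor:smoothed}).

The result follows from an upper bound theorem for convex quadrics of low rank (Theorem~\ref{thm:ubt}). The exponent has a simple explanation. A one-parameter family of $k$-flats sweeps out a surface of dimension $k+1$. Asking a sphere to touch this surface at a prescribed point imposes $k+2$ conditions, which are linear after lifting. Prescribing the point uses up the family itself and at most $k$ other families. So $k+2$ dimensions support at most $k+1$ independent families.

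To apply this count, we must extract continuous families from a finite input. We do so in an ultraproduct, with Hrushovski's pseudofinite dimension~\cite{Hrushovski13,BB21}. Some ingredients have known relatives. Lemma~\ref{lem:tame} is a semi-algebraic case of the theory of convex valuations~\cite{DL95}. Lemma~\ref{lem:indep} is modelled on stable domination~\cite{HHM08}. Step~1 in Section~\ref{sec:round} plays the role of passing to an expanding sub-hypergraph, as in~\cite{ST22}.

\section{Preliminaries}

Fix $0\le k<d$. Let $L$ be a set of $n$ flats in $\R^d$, each the affine hull of at most $k+1$ integer points with coordinates in $[-\Delta,\Delta]$. The \emph{label} $N(x)$ of a point $x$ is the set of sites nearest to $x$. A \emph{feature} is a connected component of the set of points with a given label. The \emph{complexity} of the diagram is the number of features. We assume \emph{general position}: no label has more than $d+1$ sites.

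\begin{definition}
A \emph{quadric of rank $k$} in dimension $D$ is a polynomial $f(h)=A(h)-|U(h)|^2$, where $A$ is an affine function and $U$ is an affine map with $k$ components, possibly zero. Given a set $\F$ of such quadrics, a point $h$ is \emph{feasible} if $f(h)\ge0$ for all $f\in\F$. Its \emph{tight set} is $\{f\in\F\mid f(h)=0\}$.
\end{definition}

Quadrics of rank $k$ remain so under positive scaling and under restriction to affine subspaces. A site $\ell$ gives the quadric $f_\ell(x,t)=t+\dist(x,\ell)^2-|x|^2$ on $\R^{d+1}$, where $U$ is the projection onto the direction of $\ell$. The point $(x,|x|^2-\dist(x,L)^2)$ is feasible, and its tight set corresponds to $N(x)$.

\begin{lemma}\label{lem:special}
There is a finite set of \emph{special points} such that the complexity of the diagram is at most a constant times the number of their labels. Their coordinates are roots of nonzero integer polynomials of degree $O(1)$ with coefficients at most $O(\Delta^{O(1)})$.
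\end{lemma}

\begin{proof}
For each set $X$ of at most $d+1$ sites, take a semi-algebraic triangulation of $\R^d$ compatible with the diagram of $X$. Its open cells can be defined by formulas of bounded length in the coordinates of $X$~\cite{BPR06}. Order points lexicographically by the key $(|x|^2,x_1,\dots,x_d)$. Call $x$ special if it is a local minimum of the key on its cell in the triangulation for $X=N(x)$. The key is injective, so the local minima on a cell form a semi-algebraic set that contains no arc. Hence each $X$ has $O(1)$ special points, and quantifier elimination bounds their coordinates as claimed.

Let $x$ minimize the key on the closure of a feature. Near $x$, the diagram agrees with that of $N(x)$. So this closure contains a neighborhood of $x$ in its cell, and $x$ is special. Only $O(1)$ features have $x$ in their closure.
\end{proof}

\paragraph{Valued fields.}
We use semi-algebraic geometry and calculus over real closed fields~\cite{BPR06}, and basic valuation theory~\cite{EP05}. Nash functions are the smooth semi-algebraic functions. Let $K$ be a real closed field with a valuation $v$ whose ring $\OO$ is convex. Elements of positive valuation are \emph{infinitesimal}, and those of valuation $0$ are \emph{units}. The residue of $x\in\OO$ is $\bar x$, and the residue field $\kappa$ is real closed. Any real closed subfield of $\kappa$ lifts to a subfield of $\OO$: lift a transcendence basis and take the real closure.

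\begin{lemma}\label{lem:ball}
Let $K_0\subset K$ be a subfield, and let the residues of $a\in\OO^t$ be algebraically independent over the residue field of $K_0$. Every set that is semi-algebraic over $K_0$ and contains $a$ contains a ball around $a$ whose radius is a unit.
\end{lemma}

\begin{proof}
The boundary of the set lies in the zero set of a polynomial over $K_0$ whose largest coefficient is $1$. Its value at $a$ is a unit, so it has no zero in such a ball.
\end{proof}

From here through Section~\ref{sec:dimension}, $K$ is spherically complete with value group $\R$, and we identify $\kappa$ with a lifted copy in $\OO$. A \emph{box} $B$ is a product of bounded open intervals over $\kappa$, and $B(K)$ is the same box over $K$.

A semi-algebraic $C^2$ function $g$ on $B(K)$ is \emph{tame} if there is a Nash function $\bar g$ over $\kappa$, defined near the closure of $B$, such that $g-\bar g$ and its derivatives of order at most $2$ are bounded by one infinitesimal. We call $\bar g$ the \emph{reduction} of $g$. Sums, products, and compositions of tame functions are tame.

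A \emph{generic point} of $B$ is a point $\ga$ over a real closed valued extension of $K$ whose residues lie in $B$ and are algebraically independent over $\kappa$. The real closure $K'$ of $K(\ga)$ consists of the values at $\ga$ of semi-algebraic functions. Its value group is $\R$, and its residue field is algebraic over $\kappa(\bar\ga)$.

\begin{lemma}\label{lem:tame}
Let $\ga$ be a generic point of $B$.
\begin{enumerate}
\item A semi-algebraic condition over $K$ that holds at $\ga$ holds on $B'(K)$ for a sub-box $B'$.
\item A semi-algebraic function $g$ with $v(g(\ga))\ge0$ is tame on a sub-box. Its reduction is the Nash function whose value at $\bar\ga$ is the residue of $g(\ga)$.
\item Every finite-dimensional $K$-subspace of $K'$ containing $1$ has a basis of units, including $1$, whose residues are linearly independent over $\kappa$.
\end{enumerate}
For finitely many conditions and functions, one sub-box suffices.
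\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:ball}, the part of $B$ where the condition holds contains a ball over $K'$ whose radius is a unit. The supremum of the radii of the balls it contains lies in $K$, so it is not infinitesimal. Hence this part contains a box.

(2) For any semi-algebraic $E$ and partial derivative $\partial$, we have $v(\partial E(\ga))\ge v(E(\ga))$. Otherwise there are $\alpha,\beta\in K$ with $\beta/\alpha$ infinitesimal such that $|E|<\beta$ and $|\partial E|>\alpha$ at $\ga$. By (1) this holds on a box, contradicting the mean value theorem. Apply this to $E=g-\bar g$ and its first derivatives, and use (1).

(3) Finite-dimensional normed spaces over a spherically complete field have orthogonal bases with a prescribed first vector~\cite{BGR84}. Scale the basis to valuation $0$.
\end{proof}

\section{The Upper Bound Theorem and Grids}

Call a real number \emph{$(c,n)$-bounded} if it is a root of a nonzero integer polynomial of degree at most $c$ whose coefficients have absolute value at most $n^c$.

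\begin{theorem}[Upper bound theorem]\label{thm:ubt}
Fix $D$, $k$, $c$ and $\eps>0$, and let $\rho=\lfloor D(k+1)/(k+2)\rfloor$. Let $\F$ be a set of $n$ quadrics of rank $k$ on $\R^D$. Let $P$ be a set of feasible points, each tight for at most $c$ quadrics. If all coefficients and coordinates are $(c,n)$-bounded, then the points of $P$ have $O(n^{\rho+\eps})$ distinct tight sets.
\end{theorem}

\begin{theorem}\label{thm:voronoi}
For every $\eps>0$, the Voronoi diagram of $L$ has complexity $O(n^{\rho+\eps}+\Delta^\eps)$, where $\rho=\lfloor (k+1)(d+1)/(k+2)\rfloor$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:special}, the complexity is $O(n^{d+1})$, which suffices if $\Delta>n^{(d+1)/\eps}$. Otherwise, apply Theorem~\ref{thm:ubt} with $D=d+1$ to the quadrics $f_\ell$ and the lifted special points.
\end{proof}

The proof of Theorem~\ref{thm:ubt} goes through the following object. Informally, it consists of $r$ continuous families of quadrics and, for each choice of one member per family, a point that touches the chosen members and stays clear of some nearby ones.

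\begin{definition}[Grid]
An \emph{$r$-grid} in $K^D$ consists of a box $B=B_0\times B_1\times\dots\times B_r$, a semi-algebraic map $h\colon B(K)\to K^D$, and, for $1\le i\le r$, a family of quadrics of rank $k$
\[
f_{i,b}=A_{i,b}-|U_{i,b}|^2,\qquad b\in B_i(K),
\]
where $A_{i,b}$ and $U_{i,b}$ are semi-algebraic and $C^2$ in $b$. We require that $S_i(b,a)=f_{i,b}(h(a))$ is tame on $B_i\times B$, and that its reduction $s_i$ satisfies:
\begin{description}
\item[(G1)] $s_i(a_i,a)=0$ for all $a=(a_0,\dots,a_r)\in B$.
\item[(G2)] For every $b\in B_i$ there are $b'\in B_i$ arbitrarily close to $b$ such that $s_i(b',a)>0$ for all $a\in B$ with $a_i=b$, and $s_i(b,a)>0$ for all $a\in B$ with $a_i=b'$.
\end{description}
\end{definition}

The factor $B_0$ holds spare coordinates and may have dimension $0$. Passing to a sub-box preserves a grid, and we do so freely.

\begin{proposition}\label{prop:dimension}
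If $K^D$ contains an $r$-grid, then $r\le D(k+1)/(k+2)$.
\end{proposition}

\begin{proposition}\label{prop:extract}
If Theorem~\ref{thm:ubt} fails for $D$ and $k$, then, for some $K$, there is an $r$-grid in $K^D$ with $r>\rho$.
\end{proposition}

Since $r$ is an integer, the two propositions imply Theorem~\ref{thm:ubt}. We prove them in Sections~\ref{sec:dimension} and~\ref{sec:extract}, respectively.

\section{The Dimension of a Grid}\label{sec:dimension}

The main step is to find one family that can satisfy two equations on its own, without disturbing the other families.

\begin{lemma}\label{lem:two}
Consider an $r$-grid with $r\ge1$. There are an index $i\ge1$, a box $T$, a sub-box $B'$ of $\prod_{j\ne i}B_j$, a semi-algebraic map $g\colon (T\times B')(K)\to K^D$, a quadric $f=A-|U|^2$ of rank $k$, and a polynomial $q$ that is affine on every fiber of $U$, with the following properties.
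\begin{enumerate}
\item For $1\le j\le r$ with $j\ne i$, the function $f_{j,b}(g(t,a'))$ is tame. Its reduction is $s_j(b,a)$, where $a$ consists of $a'$ and $a_i=\alpha(t)$, for a Nash map $\alpha\colon T\to B_i$.
\item The functions $f\circ g$ and $q\circ g$ are tame, and the Jacobian of their reductions with respect to $t$ has rank $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases below, $f$ is a multiple of some $f_{i,b}$, and $q$ is a multiple of a derivative of $f_{i,b}$ with respect to $b$. Such a derivative has the form $\partial A-2\langle U,\partial U\rangle$, so it is affine on the fibers of $U$. It suffices to compute the reductions in (2) pointwise, since Lemma~\ref{lem:tame} then gives tameness on a sub-box.

\emph{Case 1: for some $i$, the gradient of $s_i$ with respect to $a_i$ is nonzero at a point $(a_i^0,a^0)$.} Fix all blocks of $a$ except $a_i=t$ at their values in $a^0$. Write $s(b,t)$ for the resulting function and $\gamma(b,t)$ for its gradient in $t$.

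Suppose that $\gamma$ and $\partial\gamma/\partial b_m$ are linearly dependent for all $m$, everywhere near $(a_i^0,a_i^0)$. Then the direction of $\gamma$ does not depend on $b$. So, locally, each $s(b,\cdot)$ is an increasing function of $y=s(a_i^0,\cdot)$. By (G1), $s(b,t)$ has the sign of $y(t)-y(b)$. Then $s(b,b')$ and $s(b',b)$ cannot both be positive, contradicting (G2).

Hence $\gamma$ and some $\partial\gamma/\partial b_m$ are independent at some point $(b,t)$. Take $g=h$, $f=f_{i,b}$ and $q=\partial f_{i,b}/\partial b_m$, on a small box around this point.

\emph{Case 2: for every $i$, the gradient of $s_i$ with respect to $a_i$ vanishes wherever $b=a_i$.} We create an additional parameter by moving $h(a)$ slightly toward a fixed point $h(a^*)$.

Apply Lemma~\ref{lem:tame}(3) to the span of $1$ and the coordinates of $h$. On a sub-box, $h(a)=h_0+\sum_m y_m(a)h_m$, where the vectors $h_m$ are constant, the $y_m$ are tame, and $1,\bar y_1,\bar y_2,\dots$ are linearly independent. Apply the linear part of $U_{j,b}$ to the vectors $h_m$ with $m\ge1$. Let $\lambda_j\in K$ have the least valuation among the resulting coordinates at the generic point. After shrinking again,
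\[
U_{j,b}(h(a))=U_{j,b}(h_0)+\lambda_jV_j(b,a),
\]
where $V_j$ is tame on $B_j\times B$, and either $\lambda_j=0$ or $\bar V_j$ is not constant in $a$. Choose $i$ with the largest $\lambda_i^2$, and put $\Lambda=\max(1,\lambda_i^2)$. For $a^*\in B$, expanding the square gives
\begin{equation}\label{eq:push}
\begin{aligned}
f_{j,b}\bigl(h(a)+\sigma(h(a^*)-h(a))\bigr)&=S_j(b,a)+\sigma R_j(b,a,\sigma),\\
R_j(b,a,\sigma)&=S_j(b,a^*)-S_j(b,a)+(1-\sigma)\lambda_j^2\,|V_j(b,a)-V_j(b,a^*)|^2 .
\end{aligned}
\end{equation}
Every $R_j/\Lambda$ is tame for $|\sigma|<1$. Let $p(a)$ be the reduction of $R_i(a_i,a,0)/\Lambda$.

We can choose $a^*$ so that $p\not\equiv0$. If $\lambda_i\notin\OO$, this holds because $\bar V_i$ is not constant in $a$. If $\lambda_i\in\OO$, use (G2) to choose $a$ and $a^*$ with $s_i(a_i,a^*)>0$. The second term of $R_i$ reduces to $0$ and the third is nonnegative, so $p(a)>0$. This is where the sign of $|U|^2$ matters.

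Take $a^0$ with $p(a^0)\ne0$. By (G2), there is a direction $w$ such that $s_i$ does not vanish identically when $b=a_i^0+\beta w$ and $a_i=a_i^0+tw$. On this line,
\[
s_i=(t-\beta)^\mu\chi(\beta,t,a'),
\]
where $a'$ denotes the other blocks, $\chi$ is Nash, and $\chi(\beta,\beta,a')\not\equiv0$. By (G1) and the assumption of Case~2, $\mu\ge2$. After moving $a_i^0$ slightly along the line, we may assume that $\chi_0=\chi(0,0,a')$ and $p_0=p(a_i^0,a')$ do not vanish on a sub-box $B'$.

Choose an infinitesimal $\theta>0$ such that $S_i-s_i$ and its derivatives of order at most $2$ remain infinitesimal after division by $\theta^\mu$. For $(t,\tau)\in T=(1,2)^2$, let $a=(a_i^0+\theta tw,\,a')$ and
\[
g(t,\tau,a')=h(a)+\frac{\tau\theta^\mu}{\Lambda}\bigl(h(a^*)-h(a)\bigr).
\]
By~\eqref{eq:push}, property (1) holds with $\alpha\equiv a_i^0$. Put
\[
f=\theta^{-\mu}f_{i,a_i^0},\qquad
q=\theta^{1-\mu}\,\frac{\partial}{\partial\beta}f_{i,a_i^0+\beta w}\Big|_{\beta=0}.
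\]
Again by~\eqref{eq:push}, the reductions of $f\circ g$ and $q\circ g$ are $\chi_0t^\mu+p_0\tau$ and $-\mu\chi_0t^{\mu-1}$. Their Jacobian determinant in $(t,\tau)$ is $\mu(\mu-1)\chi_0p_0t^{\mu-2}\ne0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dimension}]
We use induction on $r$; the case $r=0$ is trivial.

First consider any semi-algebraic function $\varphi$ on a box. If its gradient vanishes at a generic point, then $\varphi$ is constant on a sub-box. Otherwise, scale $\varphi$ so that the least valuation of its partial derivatives there is $0$. After we subtract a value of $\varphi$ and shrink the box, the mean value theorem and Lemma~\ref{lem:tame} make $\varphi$ tame, with nonconstant reduction. Choose a coordinate along which the reduction has nonzero derivative. By the implicit function theorem, a level set of $\varphi$ locally expresses this coordinate as a function of the others, which is tame after shrinking. We restrict to this graph and say that $\varphi$ \emph{eliminates} the coordinate.

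Now apply Lemma~\ref{lem:two}. By its property (2), $f\circ g$ and $q\circ g$ eliminate two coordinates of $T$. Then treat the $k$ components of $U\circ g$ one after another. They eliminate $k'\le k$ further coordinates, and all of them become constant.

The image of the restricted map $g$ lies in a set $E$ on which $U$, $f$ and $q$ take fixed values. Since $f$ and $q$ are affine on the fibers of $U$, the set $E$ is an affine subspace. Its direction is the common kernel of the differentials of $U$, $f$ and $q$ at any of its points. The $k'+2$ functions that eliminated a coordinate have independent differentials. Hence $\dim E\le D-k'-2$.

Discard family $i$ and every family that lost a coordinate. Move their remaining coordinates, and those of $T$, into $B_0$. At least $r-1-k'$ families survive. By property (1), they form a grid in $E$. Indeed, tameness is preserved by composition, and (G1) and (G2) for a family hold for all values of the coordinates outside its own block. By induction,
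\[
r\le 1+k'+\frac{k+1}{k+2}(D-k'-2)=\frac{k+1}{k+2}D-\frac{k-k'}{k+2}\le\frac{k+1}{k+2}D.\qedhere
\]
\end{proof}

\section{Extracting a Grid}\label{sec:extract}

In this section we prove Proposition~\ref{prop:extract}. Suppose that Theorem~\ref{thm:ubt} fails, and take an ultraproduct of counterexamples with $n\to\infty$. Thus $n$ is now an infinite integer, and $\F$ and $P$ are internal sets.

Let $F$ be the set of nonstandard reals that are $(c',n)$-bounded for some standard $c'$. It is a real closed field, and every nonzero element has absolute value between two fixed powers of $n$. Hence
\[
v(x)=-\operatorname{st}\bigl(\log|x|/\log n\bigr)
\]
is a convex valuation on $F$ with value group $\R$. We write $\OO$ and $\kappa$ for its ring and residue field. All tuples below have entries in $F$, and quadrics are identified with their coefficient vectors.

\subsection{Dimension and Independence}

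We work in a countable language that includes the ordered field, $\F$, $P$, the sets of $(c',n)$-bounded numbers, rounding, and the integers $\lceil n^\eta\rceil$ for rational $\eta>0$. A \emph{base} is a countable set $C\subset F$. Two tuples are \emph{conjugate over $C$} if they lie in the same $C$-definable sets. By saturation, a conjugation extends to any additional tuple.

For a definable set $X$, let $\delta(X)=\operatorname{st}(\log|X|/\log n)$. For a countable intersection of definable sets, take the infimum over definable supersets. Let $\delta(x/C)$ be the dimension of the set of conjugates of $x$ over $C$. It is finite, and it behaves like a normalized conditional entropy. After a countable expansion of the language, the following hold~\cite{Hrushovski13}, \cite[Section~2.1]{BB21}.
\begin{description}
\item[(D1)] $\delta(xy/C)=\delta(x/Cy)+\delta(y/C)$, and $\delta$ is invariant under simultaneous conjugation.
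\item[(D2)] A nonempty countable intersection $X$ of $C$-definable sets contains a tuple $x$ with $\delta(x/C)=\delta(X)$.
\end{description}
We call $x$ and $y$ \emph{independent over $C$} if $\delta(x/Cy)=\delta(x/C)$. This relation is symmetric by (D1). By (D2), every tuple has a conjugate over $C$ that is independent over $C$ of any given countable set.

The set $F_C=\{x\in F\mid\delta(x/C)=0\}$ is a real closed field. Let $\kappa_C\subset\kappa$ be its residue field. Adding elements of $F_C$ to $C$ changes no dimension. Whenever we conjugate over $C$, we tacitly add lifts of the countably many elements of $\kappa_C$ that are in use.

For $x\in\OO$, let $[x]_\eta$ be $x$ rounded to a multiple of $1/\lceil n^\eta\rceil$. It has the same residue as $x$, and dimension at most $\eta$. Moreover, $\bar x\in\kappa_C$ if and only if $[x]_\eta\in F_C$ for all sufficiently small $\eta$. A linear subspace of $\kappa^m$ is \emph{defined over} a subfield if its reduced echelon basis has entries in that subfield.

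\begin{lemma}\label{lem:indep}
\leavevmode
\begin{enumerate}
\item If $x\in\OO$ has the same residue as an independent conjugate $x'$ over $C$, then $\bar x\in\kappa_C$. Consequently, a subspace that coincides with an independent conjugate is defined over $\kappa_C$.
\item If $y$ and $z$ are independent over $C$, then $\kappa_{Cy}$ and $\kappa_{Cz}$ are linearly disjoint over $\kappa_C$. In particular, elements of $\kappa_{Cy}$ that are algebraically independent over $\kappa_C$ remain so over $\kappa_{Cz}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For small $\eta$, the element $[x]_\eta$ has dimension $0$ over $Cx'$. It is independent of $x'$, so it has dimension $0$ over $C$.

(2) Let $\bar y_1,\dots,\bar y_m\in\kappa_{Cy}$ be linearly independent over $\kappa_C$, with lifts included in $y$. For any $z$ independent of $y$ over $C$, let $R(z)\subset\kappa^m$ be spanned by the linear relations among the $\bar y_j$ over $\kappa_{Cz}$. Choose $z$ with $\dim R(z)$ maximal, and include in $z$ lifts of the echelon basis of $R(z)$. Let $z'$ be an independent conjugate of $z$ over $Cy$. By (D1), $zz'$ is independent of $y$ over $C$, and $z'$ is independent of $z$ over $C$. Maximality gives $R(z)=R(zz')=R(z')$. By (1), $R(z)$ is defined over $\kappa_C$, so it is zero.
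\end{proof}

\begin{lemma}\label{lem:basis}
Let $y$ be a nonzero vector over $F$ and $C$ a base. There is a tuple $\gb$ of linearly independent vectors $\gb_1,\dots,\gb_m$, independent of $y$ over $C$, such that $y=\sum_jy_j\gb_j$ with $y_j\in\OO$, and $\bar y_1,\dots,\bar y_m$ are linearly independent over $\kappa_{C\gb}$.
\end{lemma}

\begin{proof}
Call a tuple of conjugates of $y$ over $C$ \emph{free} if each member is independent of the preceding ones. Let $m$ be least such that some free $(m+1)$-tuple is linearly dependent. The \emph{volume} of $m$ vectors is the largest absolute value of an $m\times m$ minor. Free $m$-tuples have nonzero volume, and it is at least a fixed power of $n$ because their entries are uniformly bounded algebraic numbers.

For each linearly dependent free $(m+1)$-tuple, consider the largest volume of $m$ of its members. The valuations of these numbers are bounded above, and by (D2) some tuple attains their supremum. After reordering and conjugating, this tuple is $\gb_1,\dots,\gb_m,y$, where $\gb$ has the largest volume. By Cramer's rule, $y=\sum_jy_j\gb_j$ with $|y_j|\le1$.

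Suppose that the $\bar y_j$ satisfy a linear relation over $\kappa_{C\gb}$. Take $m+1$ successively independent conjugates of $y$ over $C\gb$. They form a free tuple over $C$ and lie in the span of $\gb$. Their coordinates all satisfy the same relation modulo infinitesimals. So the volume of any $m$ of them is an infinitesimal multiple of that of $\gb$, contradicting the choice of $\gb$.
\end{proof}

\subsection{Constructing One Family}\label{sec:round}

A tuple $\omega=(f_1,\dots,f_m)$ of members of $\F$ is \emph{dense over $C$} if $\delta(f_i/C\omega_{-i})>0$ for all $i$. Here $\omega_{-i}$ omits $f_i$.

By (D2), some ordered tight set has dimension greater than $\rho$. A minimal subtuple of the same dimension is dense over the empty base. Each member has dimension at most $1$, so this subtuple has $r>\rho$ members.

We perform $r$ rounds. Each round removes one member of the dense tuple and constructs one family of the grid. We maintain:
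\begin{itemize}
\item a base $C$ and a tuple $\omega$ that is dense over $C$;
\item a point $h\in P$ at which all members of $\omega$ are tight;
\item a list $z$ of \emph{parameters} in $\OO$, initially empty, whose residues are algebraically independent over $\kappa_{C\omega}$.
\end{itemize}
Let $u$ consist of $h$, $z$, and all other data of the earlier rounds. Whenever we enlarge $C$, we replace $u$ by a conjugate over the old set $C\omega$ that is independent of the new base over that set. This preserves all earlier relations. By Lemma~\ref{lem:indep}(2), it also preserves the condition on $z$.

\paragraph{Step 1: saturating the base.}
Call an extension of $C$ \emph{harmless} if it changes none of the numbers $\delta(f_i/C\omega_{-i})$. Build a chain of harmless extensions whose $j$-th term minimizes $\delta(\omega/\cdot)$, up to $1/j$, among the harmless extensions of its predecessor. The union is harmless, and we take it as the new $C$. Now no harmless extension lowers $\delta(\omega/C)$. It follows that
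\begin{equation}\label{eq:saturated}
\bigcap_i\kappa_{C\omega_{-i}}=\kappa_C .
\end{equation}
Indeed, if $\bar x$ lies in the intersection, then adding $[x]_\eta$ is harmless for small $\eta$. It lowers $\delta(\omega/C)$ by $\delta([x]_\eta/C)$, so this number is $0$. The same argument applies after we add to $C$ any tuple independent of $\omega$.

\paragraph{Step 2: coordinates.}
Apply Lemma~\ref{lem:basis} to $f_1$ and to the vector of monomials of degree at most $2$ in $h$. Choose the two bases successively independent of $\omega u$, and add them to $C$. Let $\E$ be the set of members of $\F$ in the $\OO$-span of the first basis, and let $x(e)$ be the coordinate vector of $e\in\E$. Let $y$ be the coordinate vector of the monomials of $h$. By Lemmas~\ref{lem:basis} and~\ref{lem:indep}(2), both $\bar x(f_1)$ and $\bar y$ have linearly independent entries over $\kappa_C$.

The value $e(h)$ is bilinear in $x(e)$ and $y$, and this bilinear form is nonzero. To see this, take a conjugate of $f_1$ over $C$ that is independent of $h$. It has positive dimension over $h$, so it is not among the at most $c$ quadrics tight at $h$. Hence
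\[
e(h)=\nu\,x(e)^{\mathsf T}Gy,
\]
where $\nu>0$ lies in $F_C$, and $G$ is a matrix over $F_C\cap\OO$ with $\bar G\ne0$. We say that $e$ \emph{annihilates} a subspace $H$ if $\bar x(e)^{\mathsf T}\bar GH=0$.

\paragraph{Step 3: choosing the member to remove.}
For a base $C'\supset C$, let $H(C')$ be the smallest subspace defined over $\kappa_{C'}$ that contains $\bar y$. Let $W(C')$ be the span of the vectors $\bar x(e)$ for all $e\in\E$ that annihilate $H(C')$. An independent conjugate over $C'$ of a basis of such vectors is again such a basis. So $W(C')$ is defined over $\kappa_{C'}$, by Lemma~\ref{lem:indep}(1).

The linear form $\bar x(f_1)^{\mathsf T}\bar G$ is defined over $\kappa_{C\omega}$ and vanishes at $\bar y$. Hence $\bar x(f_1)\in W(C\omega)$. If $W(C\omega)$ were defined over $\kappa_C$, it would therefore be the whole space. This would give $\bar G\bar y=0$, which is impossible by Step~2.

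By~\eqref{eq:saturated}, there is thus some $\omega'=\omega_{-i}$ such that $W(C\omega)$ is not defined over $\kappa_{C\omega'}$. In particular, $W(C\omega)\ne W(C\omega')$. Since $H(C\omega)\subset H(C\omega')$, there is an $e\in\E$ such that
\begin{equation}\label{eq:e}
e\text{ annihilates }H(C\omega),\text{ but not }H(C\omega').
\end{equation}
Replacing $e$ by a conjugate over $C\omega$, we may assume that it is independent of $u$ over $C\omega$. Then $\bar z$ is algebraically independent over $\kappa_{C\omega e}$.

\paragraph{Step 4: parameters.}
Append entries of $y$ to $z$ as long as $\bar z$ stays algebraically independent over $\kappa_{C\omega e}$. Call these entries \emph{spare}. Now $\bar y$ is the value at $\bar z$ of a Nash map defined by finitely many elements of $\kappa_{C\omega e}$. Consider the field generated over $\kappa_{C\omega'}$ by these elements and $\bar x(e)$. Choose a tuple $a$ in $F_{C\omega e}\cap\OO$ whose residues form a transcendence basis of this extension.

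Then $(\bar a,\bar z)$ is algebraically independent over $\kappa_{C\omega'}$. Moreover,
\[
\bar x(e)=\xi(\bar a),\qquad \bar y=\psi(\bar a,\bar z)
\]
for Nash maps $\xi,\psi$ over $\kappa_{C\omega'}$. Define
\[
s(b;a',\zeta)=\xi(b)^{\mathsf T}\bar G\,\psi(a',\zeta).
\]
By~\eqref{eq:e}, $s(\bar a;\bar a,\bar z)=0$. By algebraic independence, $s$ vanishes identically on the diagonal $b=a'$ near this point. This will give (G1). The next lemma will give (G2), and it is the only place where feasibility is used.

\begin{lemma}\label{lem:positive}
There is a ball around $\bar z$ over $\kappa$ such that, for suitable $b$ arbitrarily close to $\bar a$, both $s(b;\bar a,\cdot)$ and $s(\bar a;b,\cdot)$ are positive on this ball.
\end{lemma}

\begin{proof}
Let $\kappa_0\subset\kappa_{C\omega'}$ be a countable real closed field over which $\xi$, $\psi$, $\bar G$ and $H(C\omega')$ are defined. Identify it with a lift in $F_{C\omega'}\cap\OO$, and let $C_1=C\omega'\cup\kappa_0$. For some rational $\gamma>0$, the entries of $x(e)$, $y$ and $G$ are within $n^{-\gamma}$ of those of $\xi(a)$, $\psi(a,z)$ and $\bar G$.

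Let $t$ be the length of $a$. Take $t+1$ successively independent conjugates $(h_j,z_j)$ of $(h,z)$ over $C_1\omega ea$. Let $\sigma$ be the tuple consisting of $\omega$, $e$, $a$ and all $(h_j,z_j)$. For a conjugate $\sigma^*$ of $\sigma$ over $C_1$, consider the \emph{cross values}
\[
e^*(h_j)/\nu\qquad\text{and}\qquad e(h_j^*)/\nu .
\]
They are nonnegative, because the points of $P$ are feasible. They lie within $n^{-\gamma/2}$ of $s(a^*;a,z_j)$ and $s(a;a^*,z_j^*)$, respectively.

If $\sigma^*$ is independent of $\sigma$ over $C_1$, then all cross values are units. Indeed, by Lemma~\ref{lem:indep}(2), the smallest subspace over $\kappa_{C_1\sigma^*}$ containing the residue coordinate vector of $h_j$ is still $H(C\omega')$. By~\eqref{eq:e}, $e^*$ does not annihilate it. The other cross values are symmetric.

We need instead a conjugate that is close to $\sigma$. For $\eta>0$, let $\sigma^*$ be an independent conjugate of $\sigma$ over $C_1$ together with the roundings $[a]_\eta$ and $[z_j]_\eta$. Then $a^*-a$ and all $z_j^*-z_j$ are infinitesimal, and
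\[
\delta(\sigma\sigma^*/C_1)\ge2\delta(\sigma/C_1)-O(\eta).
\]
For some $\eta$, all cross values of this pair exceed $n^{-\gamma/3}$. Otherwise, the pairs of conjugates with some cross value at most $n^{-\gamma/3}$ would form a set of dimension $2\delta(\sigma/C_1)$. By (D2), this set would contain an independent pair, which we have excluded. For such an $\eta$, we get $s(a^*;a,z_j)>0$ and $s(a;a^*,z_j^*)>0$ for all $j$.

The residue field of $\kappa_0(a,a^*)$ has transcendence degree at most $t$ over $\kappa_0(\bar a)$. The tuples $\bar z_1,\dots,\bar z_{t+1}$ are jointly algebraically independent over $\kappa_0(\bar a)$, by Lemma~\ref{lem:indep}(2). So one of them, say $\bar z_j$, is algebraically independent over that residue field. By Lemma~\ref{lem:ball}, the signs of $s(a^*;a,\cdot)$ and $s(a;a^*,\cdot)$ are constant on a ball around $z_j$ whose radius is a unit. This ball contains $z_j^*$, so both functions are positive on it.

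Finally, consider the balls around $z_j$, of radius at most $1$, on which $s(b;a,\cdot)$ and $s(a;b,\cdot)$ are both positive for some $b$ with $|b-a|\le\lambda$. Let $R(\lambda)$ be the supremum of their radii, or $0$ if there are none. The function $R$ is nondecreasing and semi-algebraic over the real closure of $\kappa_0(a,z_j)$, a field that embeds into $\kappa$ by taking residues. If $R(\lambda)\to0$ as $\lambda\to0$, then $R(\lambda)\le\lambda^\alpha$ near $0$ for a rational $\alpha>0$. Then $R(|a^*-a|)$ would be infinitesimal, which it is not. So the limit is positive. This is the claim for $(\bar a,\bar z_j)$, and hence for its conjugate $(\bar a,\bar z)$.
\end{proof}

\paragraph{Step 5: preparing the next round.}
The maps $\xi$ and $\psi$ are defined by finitely many elements of $\kappa_{C\omega'}$. Add to $C$ the roundings $[\cdot]_\eta$ of their lifts. For small $\eta$, these lie in $F_{C\omega'}$ and have total dimension $O(\eta)$. So $\kappa_{C\omega'}$ does not change, $\omega'$ stays dense, and $\xi$ and $\psi$ are now defined over $\kappa_C$. Replace $\omega$ by $\omega'$ and append $a$ to $z$. All invariants hold again.

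\subsection{Assembling the Grid}

\begin{proof}[Proof of Proposition~\ref{prop:extract}]
After $r$ rounds, $\omega$ is empty. Write the parameters as $\ga=(\ga_0,\ga_1,\dots,\ga_r)$, where $\ga_0$ collects the spare entries and $\ga_i$ is the tuple $a$ of round $i$. Their residues are algebraically independent over $\kappa_C$. Round $i$ provides two bases, the data $\nu_i$ and $G_i$, and Nash maps $\xi_i,\psi_i,s_i$ over $\kappa_C$. We lift these maps to $F_C$, and regard $\psi_i$ and $s_i$ as functions of all the parameters.

For a small rational $\gamma>0$, consider the following conditions on $b$ and on $a$.
\begin{itemize}
\item Some quadric of rank $k$ has coordinates within $n^{-\gamma}$ of $\xi_i(b)$ in the first basis of round $i$.
\item Some point has, for every $i$, a monomial vector with coordinates within $n^{-\gamma}$ of $\psi_i(a)$ in the second basis of round $i$.
\end{itemize}
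They are semi-algebraic over $F_C$. They hold at $b=\ga_i$ and $a=\ga$, as witnessed by the quadric $e$ of round $i$ and by $h$. By Lemma~\ref{lem:ball}, they hold on a box around $\bar\ga$.

The conclusion of Lemma~\ref{lem:positive} is a semi-algebraic property of a point whose coordinates are algebraically independent over $\kappa_C$. The radius of the ball can be chosen as a semi-algebraic function of the point, and this function is continuous there. So the property holds on a neighborhood with a uniform radius. Every sufficiently small box around $\bar\ga$ then satisfies (G1) and (G2).

Let $K$ be a maximal immediate extension of $F$. It is real closed and spherically complete, with value group $\R$ and residue field $\kappa$. The two conditions still hold on the box over $K$. Choose their witnesses $f_{i,b}=A_{i,b}-|U_{i,b}|^2$ and $h(a)$ semi-algebraically. By Lemma~\ref{lem:tame}, on a sub-box the families are $C^2$ and the coordinate vectors $x_i(b)$ and $y_i(a)$ are tame, with reductions $\xi_i$ and $\psi_i$. Divide the $i$-th family by $\nu_i$. Then $S_i(b,a)=x_i(b)^{\mathsf T}G_iy_i(a)$ is tame with reduction $s_i$. We have obtained an $r$-grid with $r>\rho$.
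\end{proof}

\section{Tightness and Related Aspects}

\subsection{A Matching Lower Bound}

The following construction is Glisse's aggregation of grids~\cite{Glisse21}, which he gives for lines and, when $k+2$ divides $d+1$, for $k$-flats. We include it to cover all $k$ and $d$ and to check the precision.

\begin{proposition}\label{prop:lower}
For all $0\le k<d$, there are sets of $n$ flats of dimension $k$ in general position in $\R^d$, with $\Delta=n^{O(1)}$, whose Voronoi diagram has $\Omega(n^\rho)$ vertices.
\end{proposition}

\begin{proof}
Let $m=\lceil(d+1)/(k+2)\rceil$. Write $d+1=\sum_{i=1}^m(d_i+1)$, with $d_i=k+1$ for $i<m$ and $0\le d_m\le k+1$. Then $d_1=k+1$ and $\sum_i d_i=\rho$. Write the points of $\R^d$ as $(y_1,\dots,y_m,w)$, with $y_i\in\R^{d_i}$ and $w\in\R^{m-1}$. Choose affinely independent integer points $c_1,\dots,c_m\in\R^{m-1}$.

In $\R^{d_i}$, take the hyperplanes $t_1=2j$ and $t_l=4j$, for $2\le l\le d_i$ and $0\le j\le N$. Place them in the subspace where $w=c_i$ and all other $y$-blocks are zero. These are the sites of group $i$. If $d_m=0$, group $m$ has the single site $(0,\dots,0,c_m)$. Extend the sites of group $m$ along fixed coordinate directions of $y_1$ until they have dimension $k$.

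The order of distances within group $i$ depends only on $y_i$. At each of the $N^{d_i}$ points $y_i=(2j_1+1,4j_2+1,\dots,4j_{d_i}+1)$, exactly $d_i+1$ sites of the group are nearest. The difference of the squared distances to groups $i$ and $j$ is affine in $w$, with gradient $2(c_j-c_i)$. So a unique $w$ makes all groups equidistant.

This gives $N^\rho$ vertices for $O(N)$ sites. The bisectors meet transversally at each of them. All coordinates, margins and inverse Jacobians are polynomially bounded, so these vertices survive any perturbation of size $N^{-c}$ for a large constant $c$. The configurations that violate general position lie on a hypersurface of polynomial degree. Hence some perturbation on a lattice of polynomial fineness avoids them. Scaling makes all coordinates integral.
\end{proof}

\subsection{Perturbed Real Inputs}

\begin{corollary}\label{cor:smoothed}
Fix $c$ and $\eps>0$. Take any $n$ flats, each given by $k+1$ points in $[-1,1]^d$ with real coordinates. Perturb every coordinate independently and uniformly in $[-n^{-c},n^{-c}]$. The expected complexity of the Voronoi diagram is $O(n^{\rho+\eps})$.
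\end{corollary}

\begin{proof}
General position, and the set of labels that have special points, are determined by the signs of a fixed finite set of nonzero polynomials, each evaluated on all tuples of $d+2$ sites. For a large constant $c'$, all these values have absolute value at least $n^{-c'}$ with probability $1-O(n^{-d-1})$. In that event, rounding the input to a sufficiently fine polynomial precision changes no sign. Apply Theorem~\ref{thm:ubt} to the rounded input. The argument of Lemma~\ref{lem:special} bounds the complexity of the unrounded diagram by the same number of labels. In the remaining event, general position holds almost surely and the complexity is $O(n^{d+1})$.
\end{proof}

\subsection{Outlook}

Theorem~\ref{thm:ubt} applies to any quadrics of rank $k$, so it also covers power diagrams of flats with weights of polynomial precision. It does not improve the bound for the farthest diagram of lines, whose quadrics have rank $d-1$. By~\cite{BPS24}, the worst-case complexity of that diagram is $\Omega(n^{d-1})$, which exceeds our bound for the nearest diagram when $d\ge6$.

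Our proof uses compactness and gives no explicit constants. It needs polynomial precision to obtain a valuation with real values; in particular, the extremal basis of Lemma~\ref{lem:basis} need not exist for coordinates spread over super-polynomial scales. The main remaining question is whether such inputs can raise the exponent, or whether the term $\Delta^\eps$ in Theorem~\ref{thm:voronoi} can be removed.

\end{document}
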